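\documentclass[11pt, oneside]{article}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\var}{\operatorname{Var}}
\newcommand{\cov}{\operatorname{Cov}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\eps}{\varepsilon}

\title{Percolation for the critical FK-Ising model in five dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the clusters of the infinite-volume FK-Ising model on $\ZZ^5$. At criticality, we show that the origin is connected to distance $N$ with probability of order $N^{-3/2}$. This proves a conjecture of van Engelenburg, Garban, Panis and Severo; the previous upper bound was $N^{-1}$. We also show that the cluster of the origin has at least $n$ vertices with probability of order $n^{-3/7}$, that the largest cluster in a box of side $N$ has size of order $N^{7/2}$, and that the gap exponent is $7/4$. The proof adapts the exploration martingale that Ding and Wirth used for the Gaussian free field.
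\end{abstract}

\section{Introduction}

\subsection{The FK-Ising model}

This paper concerns the percolation representation of the Ising model, at and slightly below its critical point. We first define the model. For $\beta>0$ and a finite set $D\subset\ZZ^d$, let $E(D)$ be the set of nearest-neighbor edges with both endpoints in $D$. The Ising model on $D$ gives to $\sigma\in\{\pm1\}^D$ a probability proportional to $\exp(\beta\sum_{xy\in E(D)}\sigma_x\sigma_y)$. Given $\sigma$, we declare each edge whose endpoints have equal spins to be open with probability $p=1-e^{-2\beta}$, independently, and we declare all other edges closed. Let $\omega$ be the set of open edges, and let $\PP_{D,\beta}$ be the joint law of $(\sigma,\omega)$. This is the Edwards--Sokal coupling (see \cite{Grimmett}). The law of $\omega$ is the FK-Ising model,
\begin{equation}\label{eq-FK}
\PP_{D,\beta}(\omega)\propto 2^{k(\omega)}(e^{2\beta}-1)^{|\omega|},
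\end{equation}
where $k(\omega)$ is the number of clusters of $(D,\omega)$. Given $\omega$, the clusters carry independent uniform signs. In particular
\[
G_{D,\beta}(x,y):=\E_{D,\beta}[\sigma_x\sigma_y]=\PP_{D,\beta}(x\lra y).
\]
We set $G_{D,\beta}(x,y)=0$ unless both $x$ and $y$ belong to $D$, even when $x=y$.

The law of $\omega$ is stochastically increasing in $D$ and in $\beta$. As $D\uparrow\ZZ^d$, the measures converge to a translation-invariant measure $\PP_\beta$. We write $\cC$ for the vertex set of the cluster of the origin, $G_\beta(x)=\PP_\beta(0\lra x)$, and $\chi(\beta)=\E_\beta|\cC|$. The critical point is denoted by $\beta_c$. For $\beta\le\beta_c$, wired boundary conditions lead to the same infinite-volume measure \cite{ADS}.

\subsection{Main results}

Let $V_N=[-N,N]^d\cap\ZZ^d$, let $\partial V_N=V_N\setminus V_{N-1}$, and define the one-arm probability
\[
\pi_{N,\beta}=\PP_\beta(0\lra\partial V_N).
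\]
Our first result determines its order at criticality.

\begin{theorem}\label{thm-arm}
Let $d=5$. There exist $c,C>0$ such that for all $N\ge1$,
\[
cN^{-3/2}\le\pi_{N,\beta_c}\le CN^{-3/2}.
\]
\end{theorem}

The lower bound is due to van Engelenburg, Garban, Panis and Severo \cite{EGPS}, who conjectured that the exponent is $3/2$. The upper bound is new. Since $G_{\beta_c}(x)$ is of order $|x|^{-3}$ (see Theorem~\ref{thm-inputs}), it follows that the hyperscaling relation $G_{\beta_c}(x)\asymp\pi_{|x|,\beta_c}^2$ holds in five dimensions.

The second result describes the volumes of critical clusters. Let $K_N$ be the largest number of vertices of $V_N$ that belong to a single cluster.

\begin{theorem}\label{thm-volume}
Let $d=5$. There exist $c,C>0$ such that for all $n\ge1$,
\begin{equation}\label{eq-volume}
cn^{-3/7}\le\PP_{\beta_c}(|\cC|\ge n)\le Cn^{-3/7},
\end{equation}
and for all $0<\delta<1$,
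\begin{equation}\label{eq-largest}
\limsup_{N\to\infty}\PP_{\beta_c}\big(K_N\notin[\delta N^{7/2},\delta^{-1}N^{7/2}]\big)\le C\delta^{4/21}.
\end{equation}
\end{theorem}

The third result identifies the subcritical half of the critical window, together with all the moments of the cluster size.

\begin{theorem}\label{thm-window}
Let $d=5$. There exist $c,C>0$ such that for all $0<\eps\le\beta_c/2$,
\begin{align}
\pi_{N,\beta_c-\eps}&\le CN^{-3/2}e^{-cN\sqrt\eps},&&N\ge1,\label{eq-window-upper}\\
\pi_{N,\beta_c-\eps}&\ge cN^{-3/2},&&1\le N\le c\eps^{-1/2}.\label{eq-window-lower}
\end{align}
Moreover, for each integer $k\ge1$ there exist $c_k,C_k>0$ such that for all such $\eps$,
\begin{equation}\label{eq-moments}
c_k\,\eps^{-1-\frac74(k-1)}\le\E_{\beta_c-\eps}|\cC|^k\le C_k\,\eps^{-1-\frac74(k-1)}.
\end{equation}
\end{theorem}

\subsection{Related work}

The Ising spins have mean-field behavior for $d>4$ \cite{Aizenman,Frohlich}. Chayes, Coniglio, Machta and Shtengel \cite{CCMS} predicted that the FK clusters nevertheless have upper critical dimension six; see also the numerical and field-theoretic studies \cite{FZD,WJ}. The prediction was confirmed in \cite{EGPS}. There it is shown that $\pi_{N,\beta_c}$ is of order $N^{-2}$ for $d>6$, equals $N^{-2+o(1)}$ for $d=6$, and equals $N^{-1+o(1)}$ for $d=4$. The volume exponent is computed there for $d\ge6$. For $d=5$, the results of \cite{EGPS} give
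\[
cN^{-3/2}\le\pi_{N,\beta_c}\le CN^{-1},
\]
and we know of no later improvement. The upper bound comes from the one-arm probability in a box with wired boundary. That probability really is of order $N^{-1}$, so a proof of Theorem~\ref{thm-arm} cannot pass through it. For recent progress in three dimensions, see \cite{Poly3,Scaling3}.

The exponents in Theorems~\ref{thm-arm} and~\ref{thm-volume} are those of the sign clusters of the Gaussian free field on the metric graph of $\ZZ^5$. For that model they were obtained by Cai and Ding \cite{CD1,CD2} and by Drewitz, Pr\'evost and Rodriguez \cite{DPR1,DPR2}. Those proofs use the exact coupling of the field with random walk loops, which we do not have for the Ising model.

Our main tool comes from the earlier work of Ding and Wirth \cite{DW} on the free field. They explore a cluster and follow the conditional expectation of an average of the field. The resulting martingale has a quadratic variation equal to the decrease in the conditional variance, which is in turn expressed through Green's functions. We use this construction for two observables.
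\begin{itemize}
\item For the magnetization in a box of side $r$, the martingale is nonnegative and ends at the volume of the cluster in the box. Its remaining variance is always $O(r^7)$. Hence the second moment of this volume is at most $Cr^{7/2}$ times its first moment. The conclusion is analogous to Hutchcroft's universal tightness bound for Bernoulli percolation \cite{Hutchcroft1}.
\item For the number of open edges, the quadratic variation controls how fast the law of $\cC$ changes with $\beta$. We bound the decrease in the variance by the decrease in the two-point function. The Gaussian formula for fourth moments is replaced here by the monotonicity of the Ursell function, a theorem of Camia, Jiang and Newman \cite{CJN}.
\end{itemize}
The overall plan is to compare the critical model with a subcritical one whose correlation length is a small multiple of $N$, and then to induct on $N$. We take this plan from \cite{EGPS,EGPS2}, where the comparison is made by the entropic method of Dewan and Muirhead \cite{DM} (see also \cite{Hutchcroft2}). Our contribution is a comparison, Proposition~\ref{prop-compare}, which is sharp in five dimensions. As in \cite{EGPS}, the correlation length is controlled by a result of Duminil-Copin and Panis \cite{DP}.

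\subsection{Discussions on future directions}

We mention three questions that the present work leaves open.
\begin{itemize}
\item The critical window is not symmetric. Since $\PP_\beta(|\cC|=\infty)\ge c(\beta-\beta_c)^{1/2}$ just above $\beta_c$ \cite{ABF}, the one-arm probability is much larger than $N^{-3/2}$ once $\beta-\beta_c\gg N^{-3}$. We expect $N^{-3}$ to be the width of the supercritical half of the window.
\item For $d=6$ our argument gives the same bound $CN^{-2}\log N$ as \cite{EGPS}. The correct power of the logarithm is not determined by it.
\item It is natural to ask whether the critical clusters in five dimensions have the same scaling limit as those of the free field, which is constructed in \cite{CD3}.
\end{itemize}

\subsection{Notation conventions and organization}

We write $|x|$ for the $\ell_\infty$-norm of a vector and $|A|$ for the cardinality of a set. Sums over $x\sim y$ run over ordered pairs of nearest neighbors. We always take $\beta\in[\beta_c/2,\beta_c]$, so that $p$ stays away from $0$ and $1$, and we drop $\beta$ from the notation when it is fixed. The constants $c,C>0$ may change from line to line and depend only on $d$. Those written $c_k,C_k$ may also depend on $k$. We write $f\asymp g$ when $cg\le f\le Cg$.

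Section~\ref{sec-martingale} defines the exploration martingale and proves two estimates for it, in any dimension. Section~\ref{sec-five} specializes to $d=5$ and proves the three theorems.

\section{Exploration Martingale}\label{sec-martingale}

In this section $d\ge2$ and $D$ is a finite set containing the origin. We start with the correlation inequalities that we need. For $x,y,u,v\in D$, the fourth Ursell function is
\[
U_D(x,y,u,v)=\E_D[\sigma_x\sigma_y\sigma_u\sigma_v]-G_D(x,y)G_D(u,v)-G_D(x,u)G_D(y,v)-G_D(x,v)G_D(y,u).
\]
We set $U_D=0$ if one of the four points is outside $D$.

\begin{theorem}\label{thm-ineq}
Let $D'\subset D$.
\begin{enumerate}
\item[(i)] {\rm(Griffiths \cite{Griffiths})} We have $0\le G_{D'}\le G_D$. In the presence of nonnegative external fields, every spin has nonnegative mean.
\item[(ii)] {\rm(Griffiths--Hurst--Sherman \cite{GHS})} For the Ising model on $D$ with nonnegative external fields, $\cov(\sigma_x,\sigma_y)\le G_D(x,y)$.
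\item[(iii)] {\rm(Lebowitz \cite{Lebowitz}; Camia--Jiang--Newman \cite{CJN})} We have $U_D\le U_{D'}\le0$.
\item[(iv)] {\rm(Simon--Lieb \cite{Simon,Lieb}, in the form of \cite{DT})} For $S\subset D$, $z\in S$ and $x\in D\setminus S$,
\[
G_D(z,x)\le\beta\sum_{u\sim v:\ u\in S,\ v\notin S}G_S(z,u)G_D(v,x).
\]
\end{enumerate}
\end{theorem}

To be precise about (iii), \cite{Lebowitz} gives $U_D\le0$, and \cite{CJN} shows that $-U_D$ is increasing in each ferromagnetic coupling constant. This gives (iii) when the four points are distinct and lie in $D'$. If one of them is outside $D'$, only $U_D\le0$ is needed. If two of them coincide, then $U_D(x,x,u,v)=-2G_D(x,u)G_D(x,v)$ and (i) applies.

We also use the domain Markov property of \eqref{eq-FK}: if $K$ is the union of the clusters meeting a fixed set, then given $K$ the edges of $E(D\setminus K)$ are distributed as under $\PP_{D\setminus K}$.

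We now define the exploration. For the rest of this section we condition on $\sigma_0=1$, which does not affect the law of $\omega$. Fix an ordering of $E(D)$ and let $\cI_0=\{0\}$. At step $t+1$, examine the first unexamined edge with exactly one endpoint in $\cI_t$. If it is open, add its other endpoint to $\cI_t$ to form $\cI_{t+1}$; otherwise set $\cI_{t+1}=\cI_t$. When no such edge remains, the process stays constant, and its final value is $\cI_\infty=\cC$. Let $\cF_t$ be generated by the first $t$ steps.

\begin{proposition}\label{prop-markov}
Given $\cF_t$, the spins on $\cI_t$ equal $1$, and the spins on $D\setminus\cI_t$ form an Ising model on $D\setminus\cI_t$ with nonnegative external fields. The next edge to be examined, if there is one, is open with conditional probability in $[p/2,p]$. Given $\cF_\infty$, the configuration on $D\setminus\cC$ has law $\PP_{D\setminus\cC}$ and is independent of the edges of $E(\cC)$.
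\end{proposition}

\begin{proof}
The weight of $(\sigma,\omega)$ is proportional to
\[
\prod_{xy\in E(D)}\big[(1-p)\one_{xy\notin\omega}+p\,\one_{xy\in\omega}\one_{\sigma_x=\sigma_y}\big].
\]
A history of the exploration fixes the states of the examined edges and nothing else. The open ones span $\cI_t$ and force its spins to be $1$. The closed ones contribute a constant. Summing over the state of an unexamined edge $xy$ gives the factor $e^{\beta(\sigma_x\sigma_y-1)}$. Hence the spins outside $\cI_t$ form an Ising model in which the field at $y$ is $\beta$ times the number of unexamined edges from $y$ to $\cI_t$.

If the next edge leads to $y$, it is open with conditional probability $p\,\PP(\sigma_y=1\mid\cF_t)$. This lies in $[p/2,p]$ by Theorem~\ref{thm-ineq}(i). At the end, all edges between $\cC$ and $D\setminus\cC$ have been examined and are closed, so the weight factorizes.
\end{proof}

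For a function $X$ of $(\sigma,\omega)$, the \emph{exploration martingale with observable $X$} is
\[
M_t=\E[X\mid\cF_t].
\]
Its quadratic variation is $\langle M\rangle_t=\sum_{i<t}\E[(M_{i+1}-M_i)^2\mid\cF_i]$. By orthogonality of the increments and the law of total variance,
\begin{equation}\label{eq-QV}
\E\langle M\rangle_\infty=\var(M_\infty)=\var(X)-\E\big[\var(X\mid\cF_\infty)\big].
\end{equation}
For the free field the corresponding identity holds pathwise \cite{DW}. Its averaged form will be enough here.

Our first observable is the magnetization of a set.

\begin{proposition}\label{prop-moments}
Let $A\subset D$ be nonempty and let $s^2=\sum_{x,y\in A}G_D(x,y)$. For every integer $k\ge1$,
\[
\E_D|\cC\cap A|^k\le C_k\,s^{k-1}\,\E_D|\cC\cap A|.
\]
\end{proposition}

\begin{proof}
Take $X=\sum_{x\in A}\sigma_x$. By Proposition~\ref{prop-markov} and Theorem~\ref{thm-ineq}(i) and (ii),
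\begin{equation}\label{eq-mag}
M_t\ge0,\qquad M_\infty=|\cC\cap A|,\qquad \var(M_\infty\mid\cF_t)\le\var(X\mid\cF_t)\le s^2.
\end{equation}
Thus $M_0=\E_D|\cC\cap A|$. Also $M_0\le s$, because $\E[X^2]=s^2$. Each step of the exploration has two outcomes, both of conditional probability at least $\min(p/2,1-p)$. The variance bound in \eqref{eq-mag} therefore gives
\[
|M_{t+1}-M_t|\le\kappa s,\qquad\text{where }\kappa=\min(p/2,1-p)^{-1/2}.
\]

Let $b=(\kappa+2)s$ and $\tau_j=\inf\{t:M_t\ge jb\}$ for $j\ge1$. Since $M$ is nonnegative, optional stopping gives $\PP(\tau_1<\infty)\le M_0/b$. On $\{\tau_j<\infty\}$ we have $M_{\tau_j}\le jb+\kappa s$, so the martingale must gain at least $2s$ more to reach $(j+1)b$. By Kolmogorov's maximal inequality and \eqref{eq-mag}, this has conditional probability at most $1/4$. Hence $\PP(M_\infty\ge jb)\le4^{1-j}M_0/b$, and
\[
\E[M_\infty^k]\le b^{k-1}M_0+\sum_{j\ge1}\big((j+1)b\big)^k\,4^{1-j}\,\frac{M_0}{b}\le C_ks^{k-1}M_0.\qedhere
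\]
\end{proof}

Our second observable is $H=\frac2p|\omega|$. Differentiating \eqref{eq-FK} shows that for every event $\cA$ depending only on $\omega$,
\begin{equation}\label{eq-derivative}
\frac{d}{d\beta}\PP_{D,\beta}(\cA)=\cov(\one_\cA,H).
\end{equation}
The variance of $H$ is of order at least $|E(D)|$, but exploring one cluster removes only a small part of it. To state this, put
\[
\Gamma(x,u)=\max\{G_D(y,v):|y-x|\le1,\ |v-u|\le1\}.
\]

\begin{proposition}\label{prop-energy}
The exploration martingale with observable $H$ satisfies
\[
\E\langle M\rangle_\infty\le C\sum_{x,u\in D}\Gamma(x,u)\,\PP_D(x,u\in\cC).
\]
\end{proposition}

\begin{proof}
For a finite set $F$, let $W(F)$ be the variance of $\frac2p|\omega|$ under $\PP_F$. By Proposition~\ref{prop-markov}, $\var(H\mid\cF_\infty)\ge W(D\setminus\cC)$. So \eqref{eq-QV} gives
\begin{equation}\label{eq-drop}
\E\langle M\rangle_\infty\le\E\big[W(D)-W(D\setminus\cC)\big].
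\end{equation}

We next compute $W(F)$. Given $\sigma$, the edges are independent. The conditional mean of $\frac2p|\omega|$ is $\sum_{xy\in E(F)}(1+\sigma_x\sigma_y)$. Its conditional variance is $a$ times the same sum, where $a=2(1-p)/p$. In addition,
\[
\cov(\sigma_x\sigma_y,\sigma_u\sigma_v)=G_F(x,u)G_F(y,v)+G_F(x,v)G_F(y,u)+U_F(x,y,u,v).
\]
It follows that
\begin{align*}
W(F)={}&\frac12\sum_{x\sim y}\sum_{u\sim v}G_F(x,u)G_F(y,v)+\frac14\sum_{x\sim y}\sum_{u\sim v}U_F(x,y,u,v)\\
&+\frac a2\sum_{x\sim y}\big[G_F(x,x)G_F(y,y)+G_F(x,y)\big].
\end{align*}
The sums can be taken over all of $\ZZ^d$, since by our conventions a term vanishes if one of its points is outside $F$.

Now let $D'=D\setminus\cC$ and $\Delta=G_D-G_{D'}\ge0$. By Theorem~\ref{thm-ineq}(iii), the Ursell terms make a nonpositive contribution to $W(D)-W(D')$. For the other terms we use
\[
G_D(x,u)G_D(y,v)-G_{D'}(x,u)G_{D'}(y,v)\le\Delta(x,u)G_D(y,v)+G_D(x,u)\Delta(y,v).
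\]
This gives
\begin{align*}
W(D)-W(D')&\le\sum_{x\sim y}\sum_{u\sim v}\Delta(x,u)G_D(y,v)+\frac a2\sum_{x\sim y}\big[\Delta(x,x)+\Delta(y,y)+\Delta(x,y)\big]\\
&\le C\sum_{x,u\in D}\Gamma(x,u)\Delta(x,u),
\end{align*}
where we used that $\Gamma(x,u)=1$ for $x,u\in D$ with $|x-u|\le1$. Finally, by the domain Markov property,
\[
\E[\Delta(x,u)]=\PP_D(x\lra u)-\PP_D(x\lra u,\ x\notin\cC)=\PP_D(x,u\in\cC).
\]
Taking expectations and using \eqref{eq-drop} completes the proof.
\end{proof}

\section{Percolation in five dimensions}\label{sec-five}

From now on $d=5$. For a finite set $S$ containing the origin, let
\[
\varphi_\beta(S)=\beta\sum_{u\sim v:\ u\in S,\ v\notin S}G_{S,\beta}(0,u).
\]
The \emph{sharp length} $L(\beta)$ is the least integer $L\ge1$ such that $\varphi_\beta(S)<1/2$ for some $S$ with $0\in S\subset V_L$. It is infinite at $\beta_c$ \cite{DT}. We use the following known facts about the spins.

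\begin{theorem}\label{thm-inputs}
Let $d=5$ and $\beta\in[\beta_c/2,\beta_c]$.
\begin{enumerate}
\item[(i)] {\rm(Infrared bound \cite{FSS,Sokal})} $G_\beta(x)\le C(1+|x|)^{-3}$ for all $x$.
\item[(ii)] {\rm(\cite{Aizenman})} $\chi(\beta)\asymp(\beta_c-\beta)^{-1}$ for $\beta<\beta_c$.
\item[(iii)] {\rm(\cite{DP})} There is $c_0>0$ such that $G_\beta(x)\ge c_0|x|^{-3}$ whenever $2\le|x|\le c_0L(\beta)$.
\item[(iv)] {\rm(\cite{Aizenman,Frohlich,Newman})} At $\beta_c$, the sum $\sum_{x\in V_N}\sigma_x$ divided by its standard deviation converges in law to a standard Gaussian.
\end{enumerate}
\end{theorem}

Part (iv) is needed only for \eqref{eq-largest}. It holds because the variance is of order $N^7$ by (i) and (iii), while the fourth cumulant is $O(N^{13})$ by the tree diagram bound of \cite{Aizenman}, so that the criterion of \cite{Newman} applies.

The three theorems rest on the following comparison between the critical and subcritical laws of $\cC$.

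\begin{proposition}\label{prop-compare}
Let $\cA$ be one of the events $\{0\lra\partial V_N\}$ and $\{|\cC|\ge n\}$. For all $0<\eps\le\beta_c/2$,
\[
\PP_{\beta_c}(\cA)\le2\,\PP_{\beta_c-\eps}(\cA)+C\eps^{3/4},
\]
where $C$ does not depend on $N$ or $n$.
\end{proposition}

We derive it from two lemmas, which are proved in Section~\ref{sec-lemmas}. The first describes the subcritical phase beyond the sharp length.

\begin{lemma}\label{lem-subcritical}
For $\beta\in[\beta_c/2,\beta_c)$ we have $L(\beta)\asymp(\beta_c-\beta)^{-1/2}$. Moreover, for all $x\in\ZZ^5$ and $N\ge1$,
\begin{align}
G_\beta(x)&\le C(1+|x|)^{-3}e^{-c|x|/L(\beta)},\label{eq-G-decay}\\
\pi_{N,\beta}&\le2e^{-cN/L(\beta)}\,\pi_{\lceil N/2\rceil,\beta}.\label{eq-arm-decay}
\end{align}
\end{lemma}

The second combines the two martingales of Section~\ref{sec-martingale}.

\begin{lemma}\label{lem-QV}
For $\beta\in[\beta_c/2,\beta_c)$ and every finite $D\ni0$, the exploration martingale with observable $H$ satisfies
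\[
\E_{D,\beta}\langle M\rangle_\infty\le C(\beta_c-\beta)^{-5/4}.
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop-compare}]
Let $D$ be a box large enough that $f(\beta)=\PP_{D,\beta}(\cA)$ is positive. The event $\cA$ is determined by $\cC$, so it belongs to $\cF_\infty$. By \eqref{eq-derivative}, the Cauchy--Schwarz inequality and \eqref{eq-QV},
\[
f'(\beta)=\E\big[\one_\cA(M_\infty-M_0)\big]\le\sqrt{f(\beta)}\,\sqrt{\E\langle M\rangle_\infty}.
\]
Lemma~\ref{lem-QV} now gives $(\sqrt f)'(\beta)\le C(\beta_c-\beta)^{-5/8}$. Integrating, we obtain
\[
\sqrt{f(\beta_c)}\le\sqrt{f(\beta_c-\eps)}+C\eps^{3/8}.
\]
We square this inequality and let $D\uparrow\ZZ^5$. The probabilities converge because $\cA$ depends on finitely many edges.
\end{proof}

\subsection{Proof of main theorems}

We will use Proposition~\ref{prop-moments} for sets $A$ contained in a translate of $V_{2r}$, with $r\ge1$. For these, $s^2\le Cr^7$ by Theorem~\ref{thm-inputs}(i). Therefore
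\begin{equation}\label{eq-box}
\E|\cC\cap A|^k\le C_k\,r^{7(k-1)/2}\,\E|\cC\cap A|.
\end{equation}
This holds under every $\PP_{D,\beta}$ with $0\in D$ (replace $A$ by $A\cap D$), and under $\PP_\beta$ by monotone convergence.

\begin{proof}[Proof of Theorem~\ref{thm-arm}]
We begin with the upper bound. Let $R$ be a large constant and take $\eps=R^2/N^2$, where $N\ge2$ is large enough that $\eps\le\beta_c/2$. By Lemma~\ref{lem-subcritical}, $L(\beta_c-\eps)\le CN/R$. Proposition~\ref{prop-compare}, the bound \eqref{eq-arm-decay} and monotonicity in $\beta$ give
\[
\pi_{N,\beta_c}\le4e^{-cR}\,\pi_{\lceil N/2\rceil,\beta_c}+CR^{3/2}N^{-3/2}.
\]
Fix $R$ so that $4e^{-cR}\le1/4$. Then $u_N=N^{3/2}\pi_{N,\beta_c}$ satisfies
\[
u_N\le2^{-1/2}u_{\lceil N/2\rceil}+C
\]
for all large $N$. By induction, the sequence $(u_N)$ is bounded.

For the lower bound we prove a stronger statement, which will be used again. We claim that there is $c_1>0$ such that for $\beta\in[\beta_c/2,\beta_c]$ and $1\le N\le c_0L(\beta)/2$,
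\begin{equation}\label{eq-lower}
\PP_\beta\big(|\cC\setminus V_N|\ge c_1N^{7/2}\big)\ge cN^{-3/2}.
\end{equation}
Let $Y=|\cC\cap(V_{2N}\setminus V_N)|$. By Theorem~\ref{thm-inputs}(iii), $\E_\beta Y\ge cN^2$. If $Y>0$ then $0\lra\partial V_N$, so the upper bound just proved gives
\[
\E_\beta\big[Y\one_{Y<c_1N^{7/2}}\big]\le c_1N^{7/2}\pi_{N,\beta_c}\le Cc_1N^2\le\tfrac12\E_\beta Y
\]
when $c_1$ is small enough. By the Cauchy--Schwarz inequality and \eqref{eq-box},
\[
\PP_\beta(Y\ge c_1N^{7/2})\ge\frac{(\E_\beta Y)^2}{4\,\E_\beta[Y^2]}\ge\frac{c\,\E_\beta Y}{N^{7/2}}\ge cN^{-3/2}.
\]
This proves \eqref{eq-lower}. The event there implies $0\lra\partial V_N$, and at $\beta_c$ there is no restriction on $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-volume}]
By Proposition~\ref{prop-compare}, Markov's inequality and Theorem~\ref{thm-inputs}(ii),
\[
\PP_{\beta_c}(|\cC|\ge n)\le\frac{C}{\eps n}+C\eps^{3/4}.
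\]
Choosing $\eps=\frac{\beta_c}{2}n^{-4/7}$ gives the upper bound in \eqref{eq-volume}. The lower bound is \eqref{eq-lower} at $\beta_c$ with $N=\lceil(n/c_1)^{2/7}\rceil$.

We turn to \eqref{eq-largest}. Let $X_N=\sum_{x\in V_N}\sigma_x$, and let $\cC_x$ be the cluster of $x$. The clusters carry independent signs, so
\begin{equation}\label{eq-conditional}
\E_{\beta_c}[X_N^2\mid\omega]=\sum_{x\in V_N}|\cC_x\cap V_N|\ge K_N^2.
\end{equation}
By Theorem~\ref{thm-inputs}(i) and (iii), $\E_{\beta_c}[X_N^2]\asymp N^7$. Markov's inequality then gives
\[
\PP_{\beta_c}(K_N>\delta^{-1}N^{7/2})\le C\delta^2.
\]
For the other tail let $m=\delta N^{7/2}$, with $N$ large enough that $m\ge1$. By \eqref{eq-conditional} and \eqref{eq-volume},
\[
\E_{\beta_c}\big[X_N^2\one_{K_N<m}\big]\le|V_N|\,\E_{\beta_c}\big[|\cC|\wedge m\big]\le CN^5m^{4/7}=C\delta^{4/7}N^7.
\]
Hence for every $\eta>0$,
\[
\PP_{\beta_c}(K_N<m)\le\PP_{\beta_c}(|X_N|\le\eta N^{7/2})+C\delta^{4/7}\eta^{-2}.
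\]
By Theorem~\ref{thm-inputs}(iv), the upper limit of the first term as $N\to\infty$ is at most $C\eta$. We conclude by taking $\eta=\delta^{4/21}$.
\end{proof}

\subsection{Critical window}

\begin{proof}[Proof of Theorem~\ref{thm-window}]
Write $\beta=\beta_c-\eps$ and $L=L(\beta)$, and recall that $L\asymp\eps^{-1/2}$. The bound \eqref{eq-window-upper} follows from \eqref{eq-arm-decay}, monotonicity in $\beta$ and Theorem~\ref{thm-arm}. The bound \eqref{eq-window-lower} follows from \eqref{eq-lower}.

It remains to prove \eqref{eq-moments}, which says that $\E_\beta|\cC|^k$ is of order $L^{2+7(k-1)/2}$. For the upper bound, partition $\ZZ^5$ into the boxes $Q_z=(2L+1)z+V_L$ with $z\in\ZZ^5$. By \eqref{eq-G-decay}, $\E_\beta|\cC\cap Q_z|\le CL^2e^{-c|z|}$. Minkowski's inequality and \eqref{eq-box} give
\[
\big(\E_\beta|\cC|^k\big)^{1/k}\le\sum_{z\in\ZZ^5}\Big(C_kL^{7(k-1)/2}L^2e^{-c|z|}\Big)^{1/k}\le C_k\big(L^{2+7(k-1)/2}\big)^{1/k}.
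\]
For the lower bound, suppose first that $N=\lfloor c_0L/2\rfloor\ge1$. Then \eqref{eq-lower} gives
\[
\E_\beta|\cC|^k\ge c_kN^{7k/2-3/2}\ge c_kL^{2+7(k-1)/2}.
\]
Otherwise $L$ is bounded by a constant, and $|\cC|\ge1$ suffices.
\end{proof}

\subsection{Proof of technical lemmas}\label{sec-lemmas}

\begin{proof}[Proof of Lemma~\ref{lem-subcritical}]
The argument is the usual iteration of the Simon--Lieb inequality. We first extend that inequality from a target point to a target set. Let $S$ and $B=\{x_1,\dots,x_m\}$ be disjoint subsets of a finite set $D$. We claim that for $z\in S$,
\begin{equation}\label{eq-SL-set}
\PP_D(z\lra B)\le\beta\sum_{u\sim v:\ u\in S,\ v\notin S}G_S(z,u)\,\PP_D(v\lra B).
\end{equation}
Let $D_i$ be what remains of $D$ after removing the clusters of $x_1,\dots,x_{i-1}$. For $w\in D$, decompose $\{w\lra B\}$ according to the first index $i$ with $w\lra x_i$. The domain Markov property gives
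\begin{equation}\label{eq-first}
\PP_D(w\lra B)=\sum_{i=1}^m\E_D\big[G_{D_i}(w,x_i)\big].
\end{equation}
Apply Theorem~\ref{thm-ineq}(iv) in $D_i$ with the set $S\cap D_i$, and use $G_{S\cap D_i}\le G_S$. We get
\[
G_{D_i}(z,x_i)\le\beta\sum_{u\sim v:\ u\in S,\ v\notin S}G_S(z,u)\,G_{D_i}(v,x_i),
\]
which also holds trivially if $z$ or $x_i$ is outside $D_i$. Taking expectations, summing over $i$ and using \eqref{eq-first} on both sides proves \eqref{eq-SL-set}. Letting $D\uparrow\ZZ^5$, the same inequality holds under $\PP_\beta$.

Now fix $\beta<\beta_c$ and write $L=L(\beta)$. By Theorem~\ref{thm-inputs}(iii) and the bound $\chi\ge1$, we have $L^2\le C\chi(\beta)$. In particular $L$ is finite. Choose $S$ with $0\in S\subset V_L$ and $\varphi_\beta(S)<1/2$. Let $B$ be a nonempty subset of $\partial V_N$ and put $g(z)=\PP_\beta(z\lra B)$. If $|z|+L<N$, then \eqref{eq-SL-set} for the set $z+S$ gives
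\[
g(z)\le\tfrac12\max_{|v-z|\le L+1}g(v).
\]
Starting from $z=0$, we iterate this $j=\lfloor N/(2L+2)\rfloor$ times and obtain
\[
g(0)\le2^{-j}\max_{|v|\le N/2}g(v)\le2e^{-cN/L}\max_{|v|\le N/2}g(v).
\]
If $B=\partial V_N$, the last maximum is at most $\pi_{\lceil N/2\rceil,\beta}$, which proves \eqref{eq-arm-decay}. If $B=\{x\}$ with $|x|=N$, it is at most $C(1+N)^{-3}$ by Theorem~\ref{thm-inputs}(i), which proves \eqref{eq-G-decay}.

Summing \eqref{eq-G-decay} over $x$ gives $\chi(\beta)\le CL^2$. Thus $L^2\asymp\chi(\beta)$, and Theorem~\ref{thm-inputs}(ii) finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-QV}]
We estimate the sum in Proposition~\ref{prop-energy} one scale at a time. Let $r\ge1$ be an integer. Any pair $x,u$ with $|x-u|\le r$ lies in one of the boxes $rz+V_{2r}$ with $z\in\ZZ^5$, and each vertex lies in at most $5^5$ of these boxes. By \eqref{eq-box} with $k=2$,
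\begin{align*}
\sum_{x,u:\ |x-u|\le r}\PP_D(x,u\in\cC)&\le\sum_{z}\E_D|\cC\cap(rz+V_{2r})|^2\\
&\le Cr^{7/2}\sum_z\E_D|\cC\cap(rz+V_{2r})|\le Cr^{7/2}\chi(\beta).
\end{align*}
On the other hand, \eqref{eq-G-decay} and $G_D(y,v)\le G_\beta(y-v)$ give
\[
\Gamma(x,u)\le C(1+|x-u|)^{-3}e^{-c|x-u|/L},\qquad L=L(\beta).
\]
Split the pairs into those with $|x-u|\le1$ and those with $2^{j-1}<|x-u|\le2^j$ for $j\ge1$. Proposition~\ref{prop-energy} then yields
\begin{equation}\label{eq-dyadic}
\E\langle M\rangle_\infty\le C\chi(\beta)\sum_{j\ge0}2^{-3j}\,2^{7j/2}\,e^{-c2^j/L}\le C\chi(\beta)L^{1/2}.
\end{equation}
By Theorem~\ref{thm-inputs}(ii) and Lemma~\ref{lem-subcritical}, the right side is at most $C(\beta_c-\beta)^{-5/4}$.
\end{proof}

\begin{remark}
In dimension $d\ge5$, the power of $2$ in the sum in \eqref{eq-dyadic} becomes $2^{j(6-d)/2}$. The sum is bounded for $d>6$, of order $\log L$ for $d=6$, and of order $L^{1/2}$ for $d=5$. This is where the upper critical dimension six enters the proof.
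\end{remark}

\end{document}
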